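\documentclass[a4paper,UKenglish]{lipics-v2021}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\nolinenumbers
\hideLIPIcs

\newcommand{\Ot}{\tilde O}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\We}{\mathcal{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\push}{\textsf{Push}}
\newcommand{\cmp}{\textsf{Compare}}
\newcommand{\solve}{\textsf{Solve}}

\title{Strongly Polynomial Maximum Flow in a Near-Linear Number of Pulses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized strongly polynomial algorithm with $\Ot(n)$ depth and $\Ot(mn)$ work for maximum flow in directed graphs with $n$ vertices, $m$ arcs, and real arc and vertex capacities. The best depth previously known was $\Ot(m)$ [Orlin 1993; Karczmarz and Pilarski 2026]. On dense graphs that is no better than the $\Ot(n^2)$ bound of Shiloach and Vishkin [1982] and of parallel push-relabel. The same method finds a maximum flow in a graph with $k$ apices using $\Ot(k)$ planar maximum flow computations. Earlier algorithms used $O(k^3)$ such computations in general [Borradaile et al. 2017] and $O(k^2)$ in a special case [Enoch et al. 2021].

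Both results come from replacing the $O(n^2)$ pulses of push-relabel by $O(n\log n)$ pulses of a new kind. A pulse saturates all downhill arcs, relabels all vertices by solving a sparse Laplacian system, and adds at most one randomly chosen arc to that system.
\end{abstract}

\section{Introduction}

Many maximum flow algorithms proceed in rounds, or \emph{pulses}, each of which changes the flow on many arcs at once. We study two settings in which the number of pulses determines the cost of the algorithm. One is parallel computation. The other is that of \emph{$k$-apex graphs}, which become planar when $k$ vertices are deleted. In both settings we allow arbitrary real capacities and seek strongly polynomial algorithms, whose operation count does not depend on the capacities.

In the parallel setting, Shiloach and Vishkin~\cite{SV82} obtained $\Ot(n^2)$ depth and $\Ot(n^3)$ work. The push-relabel algorithm of Goldberg and Tarjan~\cite{GT88} achieves comparable bounds with $O(n^2)$ pulses. Orlin's algorithm~\cite{Orlin93} can be implemented with $\Ot(m)$ depth and $\Ot(mn^3)$ work. Recently, Karczmarz and Pilarski~\cite{KP26} obtained $\Ot(m)$ depth with $\Ot(mn)$ work, which is within polylogarithmic factors of the $O(mn)$ sequential bound~\cite{KRT94,Orlin13}. Depth $\Ot(n)$ was claimed by Peretz and Fischler~\cite{PF22}, but \cite{KP26} gives a counterexample to their argument. Thus the depth for dense graphs has remained quadratic since 1982. On the other hand, the problem is P-complete already in sparse graphs~\cite{GSS82}. As noted in~\cite{KP26}, depth $n^{1-\Omega(1)}$ with polynomial work would give truly sublinear depth for the circuit value problem, which is not known.

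For $k$-apex graphs, Borradaile et al.~\cite{BKMNW17}, following Hochstein and Weihe~\cite{HW07}, run push-relabel on the apices and realize each of its $O(k^3)$ pushes by a planar maximum flow computation. Enoch, Fox, Mesica and Mozes~\cite{EFMM21} group the pushes into $O(k^2)$ pulses. They show that a pulse costs $O(1)$ planar computations in the apex graphs that arise from Wang's treatment of vertex capacities in planar graphs~\cite{Wang19}. The treewidth-based algorithm of Dadush, Orlin, Sidford and V\'egh~\cite{DOSV26} takes $m^{1+o(1)}(k+\sqrt n)$ time on $k$-apex graphs.

Faster algorithms exist in both settings when the capacities are integers with few bits~\cite{BGJV25,CKLPPS25,DGGLPSY22}. Their bounds grow with the number of bits.

\subsection{Our results and techniques}

We compute a maximum flow in an expected $O(n\log n)$ pulses. Each pulse consists of a constant number of scans of the arcs and at most two linear systems with $O(n\log n)$ nonzero entries. This gives $\Ot(n)$ depth and $\Ot(mn)$ work (Theorem~\ref{thm:parallel}). The depth improves on~\cite{KP26} by a factor of $m/n$ at the same work, up to polylogarithmic factors, and it meets the circuit value barrier. The result extends to minimum-cost circulations with real capacities and integer costs. It does not improve the sequential running time in general graphs.

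In a $k$-apex graph we compute a maximum flow with $\Ot(k)$ planar computations, in $\Ot(km)$ time (Theorem~\ref{thm:apex}). The apex graphs of~\cite{EFMM21} have $O(n)$ arcs, so on them the time drops from $\Ot(k^2n)$ to $\Ot(kn)$. Both of our algorithms are Las Vegas.

Like push-relabel, our algorithm keeps a height for each vertex and sends flow downhill. It also keeps a sparse network of \emph{springs}. The excesses act on this network as forces, and the resulting displacement is the change of the heights. If little capacity changes direction during the displacement, then the heights have moved toward an optimal dual solution. Otherwise we sample one arc that changed direction and put a spring on it. A spring is deleted when it is stretched too far, and an arc whose spring would be very stiff is contracted instead. Only the direction of the excess vector is used, never its magnitude. For this reason there are no scaling phases, and the number of pulses is independent of the capacities.

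The algorithm can be viewed as a cutting plane method, and it borrows from that literature. Dropping constraints, and counting the remaining ones with a determinant, goes back to Atkinson and Vaidya~\cite{AV95}. Using integrality to reduce the dimension without restarting is due to Jiang~\cite{Jiang22}. Blikstad et al.~\cite{BBEMN22} use single edges as cutting planes for bipartite matching, and Daitch and Spielman~\cite{DS08} brought Laplacian solvers into flow algorithms. The closest work is the recent strongly polynomial algorithm of Ene and Nguyen~\cite{EN26} for submodular function minimization, which also runs one cutting plane method from start to finish. It uses $\Ot(n^2)$ function evaluations and $\Ot(n^3)$ other operations, and in particular it finds minimum cuts.

The main new point here is that, for flows, a dense cutting plane can be replaced by \emph{one random arc}, even when every arc has finite capacity. The constraint that this arc expresses may well be false. We show that its expected cost, in a suitable potential, is paid for by the displacement that exposed it. This keeps the linear algebra sparse. To pass from optimal heights to an exact flow we use known isolation arguments: that of Gamarnik, Shah and Wei~\cite{GSW12}, which is also used in~\cite{KP26}, and that of Fenner, Gurjar and Thierauf~\cite{FGT16}.

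\noindent{\bf Roadmap.}
Section~\ref{sec:prel} fixes notation and states the tools we cite. Section~\ref{sec:pulse} presents and analyzes the pulse algorithm in terms of an abstract oracle. Section~\ref{sec:parallel} implements the oracle for general graphs, and Section~\ref{sec:apex} implements it for $k$-apex graphs.

\section{Preliminaries}\label{sec:prel}

A \emph{network} is a loopless directed graph $G=(V,E)$ with capacities $u:E\to(0,\infty)$. We assume $n\le m\le n^{O(1)}$, and $\Ot$ hides factors polylogarithmic in $n$. A \emph{pseudoflow} is a function $x$ on $E$ with $0\le x(e)\le u(e)$. It is a \emph{circulation} if inflow equals outflow at every vertex. The \emph{residual graph} of $x$ contains $e$ if $x(e)<u(e)$, and contains the reverse of $e$ if $x(e)>0$. When arcs have costs, the reverse of $e$ has cost $-c(e)$. A circulation has minimum cost if and only if no residual cycle has negative cost. An arc is \emph{free} if $0<x(e)<u(e)$.

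\begin{remark}\label{rem:circ}
Maximum flow from $s$ to $t$ reduces to minimum-cost circulation. Give all arcs cost $0$, and add a \emph{return arc} $(t,s)$ of cost $-1$ whose capacity is the sum of all capacities. Vertex capacities are handled by splitting vertices, and multiple sources and sinks by adding two vertices.
\end{remark}

We write $[t]_+=\max\{t,0\}$, and $|v|$ for the Euclidean norm of a vector. An arithmetic operation or comparison costs one unit. As usual, a strongly polynomial algorithm must also keep all numbers of polynomial length when the input is rational. We use three known algorithms.

\begin{lemma}[\cite{PS14}]\label{lem:PS}
Let $A$ be a positive definite, symmetric, diagonally dominant matrix with $N$ nonzero entries and condition number at most $\kappa$. Given $b$ and $0<\eta<1/2$, one can compute a vector $v$ that satisfies $\|v-A^{-1}b\|_A\le\eta\|A^{-1}b\|_A$ with constant probability, in $N\log^{O(1)}(N\kappa/\eta)$ work and $\log^{O(1)}(N\kappa/\eta)$ depth. Here $\|v\|_A^2=v^\top Av$.
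\end{lemma}

\begin{lemma}[\cite{BKMNW17}]\label{lem:MSMS}
A maximum flow from a set of sources to a set of sinks in a planar network of size $N$ can be computed in strongly polynomial $O(N\log^3N)$ time.
\end{lemma}

\begin{lemma}[\cite{ST83}]\label{lem:ST}
A pseudoflow can be made acyclic, by cancelling flow on directed cycles, in $O(m\log m)$ time.
\end{lemma}

\section{An algorithm for computing optimal heights}\label{sec:pulse}

In this section $V$ is a set of $n\ge2$ elements and $F:\RR^V\to\RR$ is convex. We assume that $F$ has an \emph{integral} minimizer $y^*$ with $\|y^*\|_\infty\le R$, where the integer $R\ge2$ is known. We fix one such $y^*$ for the analysis.

\subsection{The oracle}

A \emph{hinge} is a function $\delta(y)=y_a-y_b-c$, where $a,b\in V$ and $c$ is an integer. Its gradient is the constant vector $\nabla\delta=\mathbf 1_a-\mathbf 1_b$. Note that $\delta(y^*)$ is an integer.

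We access $F$ through two operations. The operation $\push(z)$ returns a subgradient $g$ of $F$ at $z$. A subsequent call $\cmp(z,\hat z)$ returns a list of hinges $\delta_j$ with weights $r_j>0$ such that:
\begin{enumerate}[(i)]
\item $\delta_j(z)\le0<\delta_j(\hat z)$ for every $j$;
\item $F(y)\ge F(z)+g^\top(y-z)+\sum_jr_j[\delta_j(y)]_+$ for every $y\in\RR^V$;
\item equality holds in (ii) for $y=\hat z$.
\end{enumerate}
In Section~\ref{sec:parallel}, $-g$ will be the vector of excesses after all downhill arcs are saturated. The hinges will be the arcs that change direction between $z$ and $\hat z$.

\subsection{Springs and welds}

Let $T=\lceil Kn\log(nR)\rceil$ for a sufficiently large absolute constant $K$, and let $\varepsilon=10^{-5}/T$. We make no attempt to optimize constants. The algorithm maintains:
\begin{itemize}
\item a vector $z\in\RR^V$ of \emph{heights};
\item a set $\We$ of hinges, called \emph{welds}, that vanish at $z$ and whose pairs $\{a,b\}$ form a forest on $V$;
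\item a multiset $\Sp$ of \emph{springs}, where a spring $p$ is a positive multiple of a hinge. Between pulses, every spring satisfies $|p(z)|\le1$.
\end{itemize}
The components of the forest are called \emph{groups}. Let $L$ be the space of vectors that are constant on every group. Define
\[
H=R^{-2}I+\sum_{p\in\Sp}\nabla p\,\nabla p^\top,\qquad
\|v\|=\sqrt{v^\top Hv},\qquad
\|h\|_*=\max\{h^\top v: v\in L,\ \|v\|\le1\}.
\]
Thus $\|h\|_*=0$ if and only if $h$ sums to zero on every group. Also, $\|Hw\|_*=\|w\|$ for $w\in L$.

For $h$ with $\|h\|_*>0$, the procedure $\solve(h)$ returns a number $\alpha>0$ and a vector $w\in L$ with
\begin{equation}\label{eq:solve}
\tfrac15\le\|w\|\le\tfrac14\qquad\text{and}\qquad\|Hw-\alpha h\|_*\le\varepsilon .
\end{equation}
One may think of $w$ as the displacement caused by the force $\alpha h$. We will use three immediate consequences of~\eqref{eq:solve}:
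\begin{gather}
|w^\top Hv-\alpha h^\top v|\le\varepsilon\|v\|\quad\text{for all }v\in L,\label{eq:s1}\\
\tfrac16\le\alpha\|h\|_*\le\tfrac13,\label{eq:s2}\\
\alpha h^\top w\ge\|w\|^2-\varepsilon\ge\tfrac1{26}.\label{eq:s3}
\end{gather}

\begin{algorithm}
\caption{Spring-Relabel$(F,R)$}\label{alg}
\begin{algorithmic}[1]
\State $z\gets0$, \ $\Sp\gets\emptyset$, \ $\We\gets\emptyset$
\For{$T$ iterations}
  \State $g\gets\push(z)$
  \State \textbf{if} $g$ sums to zero on every group \textbf{then return} $(z,\We)$
  \State $(\alpha,d)\gets\solve(-g)$, \ $\hat z\gets z+d$
  \State $(\delta_j,r_j)_j\gets\cmp(z,\hat z)$, \ $\omega\gets\sum_jr_j\delta_j(\hat z)$
  \If{$\alpha\omega\le1/100$}
    \State $z\gets\hat z$ \Comment{a \emph{calm} pulse}
  \Else
    \State choose one hinge $\delta$, taking $\delta_j$ with probability at most $1.05\,r_j\delta_j(\hat z)/\omega$ \label{line:sample}
    \State $(\beta,w)\gets\solve(\nabla\delta)$
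    \If{$\beta<4T$}
      \State $z\gets\hat z-w/20$, \ add the spring $(\beta/60)\,\delta$ to $\Sp$
    \Else
      \State $z\gets\hat z-\theta w$, where $\theta=\delta(\hat z)/(\nabla\delta^\top w)$, \ add $\delta$ to $\We$
    \EndIf
  \EndIf
  \State delete every spring $p$ with $|p(z)|>1$ \label{line:delete}
\EndFor
\State \textbf{return} failure
\end{algorithmic}
\end{algorithm}

A \emph{pulse} is an iteration of Algorithm~\ref{alg} that does not return. By (i), the chosen hinge has $\nabla\delta^\top d>0$. Since $d\in L$, the hinge joins two different groups. Hence the second call to $\solve$ is legal, and the welds remain a forest. All moves of $z$ lie in $L$, so old welds continue to vanish at $z$. A new weld vanishes at $z$ by the choice of $\theta$.

To implement line~\ref{line:sample} for a list of $J$ hinges, round each $r_j\delta_j(\hat z)$ down to a multiple of $\omega/(100J)$ by binary search. Then sample in proportion to the rounded values, whose sum is at least $0.99\,\omega$.

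\begin{lemma}\label{lem:springs}
At all times $|\Sp|=O(n\log(RT))$.
\end{lemma}
\begin{proof}
Let $p_1,\dots,p_\sigma$ be the current springs in order of creation, and let $H_i=R^{-2}I+\sum_{j\le i}\nabla p_j\nabla p_j^\top$. When $p_i$ was created, $p_1,\dots,p_{i-1}$ were present, so the matrix $H$ of that pulse satisfied $H\succeq H_{i-1}$. Using the norm of that pulse and~\eqref{eq:s2},
\[
\nabla p_i^\top H_{i-1}^{-1}\nabla p_i\ \ge\ \nabla p_i^\top H^{-1}\nabla p_i\ \ge\ \|\nabla p_i\|_*^2\ \ge\ 360^{-2}.
\]
Therefore $\det H_i\ge(1+360^{-2})\det H_{i-1}$. On the other hand, $\sigma\le T$ and $|\nabla p_i|^2\le2T^2$, so every eigenvalue of $R^2H_\sigma$ is at most $3R^2T^3$. It follows that $(1+360^{-2})^\sigma\le(3R^2T^3)^n$.
\end{proof}

\begin{lemma}\label{lem:solve}
$\solve$ can be implemented in $n\log^{O(1)}(nR)$ expected work and $\log^{O(1)}(nR)$ expected depth. The entries of $w$ are multiples of $2^{-B}$, for a fixed $B=O(\log(nR))$.
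\end{lemma}
\begin{proof}
Let $P$ be the matrix whose columns are the indicator vectors of the groups. The matrix $A=P^\top HP$ is a graph Laplacian plus a positive diagonal matrix. It has $O(n+|\Sp|)$ nonzero entries, and its eigenvalues lie in $[R^{-2},n+2T^3]$. We have $\|Pv\|^2=v^\top Av$ and $\|h\|_*^2=(P^\top h)^\top A^{-1}(P^\top h)$. So $\|Pv\|$ and $\|h\|_*$ are within factors $(nR)^{O(1)}$ of $|v|$ and $|P^\top h|$, respectively.

Divide $P^\top h$ by its largest absolute entry, and round the result to $O(\log(nR))$ bits by binary search. Apply Lemma~\ref{lem:PS} to this vector with $\eta=(nR)^{-O(1)}$, obtaining $v$. If the solver succeeds, then $\|Pv\|$ lies between $(nR)^{-O(1)}$ and $(nR)^{O(1)}$. Binary search then finds $\lambda$ with $0.21\le\lambda\|Pv\|\le0.24$. Let $w$ be $\lambda Pv$ rounded to multiples of $2^{-B}$, and let $\alpha=\lambda/\|P^\top h\|_\infty$.

Each of the three errors is magnified by at most $(nR)^{O(1)}$. Sufficiently large constants in the precisions therefore give $1/5\le\|w\|\le1/4$ and $R\,|P^\top(Hw-\alpha h)|\le\varepsilon$, which imply~\eqref{eq:solve}. We test these two conditions, after squaring, and repeat if they fail.
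\end{proof}

\subsection{The number of pulses}

We measure progress with the potential
\begin{align}
\Phi&=\frac{|z-y^*|^2}{2R^2}+\sum_{p\in\Sp}\Big(2|p(y^*)|-p(z)\,p(y^*)+\tfrac12p(z)^2\Big)\label{eq:phi1}\\
&=\tfrac12\|z-y^*\|^2+\sum_{p\in\Sp}\Big(2|p(y^*)|-\tfrac12p(y^*)^2\Big).\label{eq:phi2}
\end{align}
The two forms agree because $p(z)-p(y^*)=\nabla p^\top(z-y^*)$. By~\eqref{eq:phi2}, moving $z$ by a vector $v$ while keeping the springs changes $\Phi$ by
\begin{equation}\label{eq:move}
v^\top H(z-y^*)+\tfrac12\|v\|^2 .
\end{equation}
By~\eqref{eq:phi1}, the price of a new spring is linear in $|p(y^*)|$ rather than quadratic. This is what allows property (ii) to pay for a random spring.

Between pulses $|p(z)|\le1$, so the term of $p$ in~\eqref{eq:phi1} is at least $|p(y^*)|+p(z)^2/2$. In particular $\Phi\ge0$, and the triangle inequality gives
\begin{equation}\label{eq:dist}
\|z-y^*\|\le\Big(\frac{|z-y^*|^2}{R^2}+\sum_pp(z)^2\Big)^{1/2}+\sum_p|p(y^*)|\le\sqrt{2\Phi}+\Phi\le2\Phi+1 .
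\end{equation}
Call a state between pulses \emph{good} if $\Phi\le4T$ and all welds vanish at $y^*$. Let
\[
\Psi=\Phi-|\Sp|/8-|\We| .
\]

\begin{lemma}\label{lem:pulse}
Consider a pulse that starts in a good state. Any weld it adds vanishes at $y^*$. The expected change of $\Phi$ is at most $1/4$, and the expected change of $\Psi$ is at most $-1/200$.
\end{lemma}
\begin{proof}
Throughout the proof, $z$, $H$, $L$ and the norms refer to the start of the pulse. Since the state is good, $z-y^*$ and $\hat z-y^*$ lie in $L$. By~\eqref{eq:dist}, both have norm at most $10T$. So the error in~\eqref{eq:s1} is at most $10^{-4}$ for either vector.

Let $\Gamma=\alpha g^\top(z-y^*)$ and $X=\sum_jr_j[\delta_j(y^*)]_+$. By~\eqref{eq:move} and~\eqref{eq:s1}, the move from $z$ to $\hat z$ changes $\Phi$ by
\begin{equation}\label{eq:first}
\Delta_1\le-\Gamma+\tfrac12\|d\|^2+10^{-4}.
\end{equation}
Property (ii) at $y^*$ says that $g^\top(z-y^*)\ge X+F(z)-F(y^*)$. Since $F(y^*)\le F(z)$,
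\begin{equation}\label{eq:g1}
\Gamma\ge\alpha X\ge0 .
\end{equation}
By (iii) we also have $F(y^*)\le F(\hat z)=F(z)+g^\top d+\omega$. Together with~\eqref{eq:s3}, this gives
\begin{equation}\label{eq:g2}
\Gamma\ge-\alpha g^\top d-\alpha\omega\ge\|d\|^2-\varepsilon-\alpha\omega .
\end{equation}
We first bound the changes that occur before line~\ref{line:delete}.

\emph{The pulse is calm.} By~\eqref{eq:first} and~\eqref{eq:g2}, both potentials change by at most
\[
-\tfrac12\|d\|^2+\varepsilon+\tfrac1{100}+10^{-4}\le-\tfrac1{200}.
\]

\emph{The pulse is not calm.} Whichever hinge $\delta$ is chosen, (i) gives $0<\delta(\hat z)\le\nabla\delta^\top d\le\|\nabla\delta\|_*/4$. Hence, by~\eqref{eq:s2},
\begin{equation}\label{eq:small}
0<\beta\,\delta(\hat z)\le\tfrac1{12}.
\end{equation}
Let $Z=\beta[\delta(y^*)]_+/10$. If $\delta_j$ is chosen then $\beta\le1/(12\,\delta_j(\hat z))$. Using $1/\omega<100\alpha$ and~\eqref{eq:g1}, we obtain the key estimate
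\begin{equation}\label{eq:key}
\mathbb E[Z]\le\sum_j\frac{1.05\,r_j\delta_j(\hat z)}{\omega}\cdot\frac{[\delta_j(y^*)]_+}{120\,\delta_j(\hat z)}=\frac{1.05\,X}{120\,\omega}\le\alpha X\le\Gamma .
\end{equation}

Suppose the spring $p=(\beta/60)\delta$ is added, and let $q=p(y^*)$. By~\eqref{eq:move} and~\eqref{eq:s1}, the move from $\hat z$ to $z'=\hat z-w/20$ changes $\Phi$ by at most
\[
-\frac{\beta}{20}\big(\delta(\hat z)-\delta(y^*)\big)+\frac{10^{-4}}{20}+\frac{\|w\|^2}{800}\le3q+10^{-4}.
\]
By~\eqref{eq:small} and~\eqref{eq:s2}, $|p(z')|\le\frac1{60}(\frac1{12}+\frac1{240})\le\frac1{600}$. So the new term in~\eqref{eq:phi1} is at most $3|q|+10^{-4}$. Now $3q+3|q|=6[q]_+=Z$. Adding~\eqref{eq:first}, we see that $\Phi$ changes by at most $Z-\Gamma+1/16$. Hence $\Psi$ changes by at most $Z-\Gamma-1/16$.

Suppose instead that $\delta$ becomes a weld. Then $\beta\ge4T$, so $\|\nabla\delta\|_*\le1/(12T)$ by~\eqref{eq:s2}, and
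\[
|\delta(y^*)|\le\delta(\hat z)+\|\nabla\delta\|_*\,\|\hat z-y^*\|\le\tfrac1{48}+\tfrac{10}{12}<1 .
\]
As $\delta(y^*)$ is an integer, it is $0$. By~\eqref{eq:small} and~\eqref{eq:s3}, $0<\theta\le13/6$. The move from $\hat z$ to $\hat z-\theta w$ therefore changes $\Phi$ by at most
\[
-\theta\beta\,\delta(\hat z)+10^{-4}\,\theta+\tfrac12\big(\tfrac{13}{24}\big)^2\le\tfrac16 .
\]
Adding~\eqref{eq:first}, we see that $\Phi$ changes by at most $-\Gamma+1/4$. Hence $\Psi$ changes by at most $-\Gamma-3/4$.

For both outcomes, $\Phi$ changes by at most $Z-\Gamma+1/4$ and $\Psi$ by at most $Z-\Gamma-1/16$. The claimed expectations follow from~\eqref{eq:key}.

\emph{Deletions.} In every case the total move of $z$ has norm at most $1/4+13/24<1$. It thus changes $p(z)$ by less than $1$ for each old spring $p$. So a spring deleted in line~\ref{line:delete} has absolute value in $(1,2)$ at the new heights, and its term in~\eqref{eq:phi1} exceeds $1/2$. Deleting it decreases both $\Phi$ and $\Psi$.
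\end{proof}

\begin{lemma}\label{lem:main}
With probability at least $3/4$, Algorithm~\ref{alg} returns a minimizer $z$ of $F$ together with a set of welds that all vanish at $y^*$. It performs $O(n\log(nR))$ pulses.
\end{lemma}
\begin{proof}
Initially $\Phi=\Psi\le n/2$, so the state is good. Let $\tau\le T$ be the number of pulses performed until the algorithm returns, fails, or first reaches a state that is not good. Let $\Phi_\tau$ and $\Psi_\tau$ be the potentials at that time. Summing Lemma~\ref{lem:pulse} over the pulses gives
\[
\mathbb E[\Phi_\tau]\le n/2+T/4\le T/2,\qquad\mathbb E[\Psi_\tau]\le n/2-\mathbb E[\tau]/200 .
\]
By the same lemma, all welds vanish at $y^*$ at time $\tau$. So the state at that time is good unless $\Phi_\tau>4T$. By Markov's inequality this has probability at most $1/8$.

By Lemma~\ref{lem:springs}, $\Psi_\tau\ge-O(n\log(RT))$. Hence $\mathbb E[\tau]=O(n\log(RT))$, which is at most $T/8$ if $K$ is large enough. So $\tau=T$ with probability at most $1/8$.

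With probability at least $3/4$, then, the algorithm returns in a good state. At that point $y^*-z\in L$ and $g$ is orthogonal to $L$. Therefore $F(y^*)\ge F(z)+g^\top(y^*-z)=F(z)$.
\end{proof}

\begin{remark}\label{rem:bits}
The weights and subgradients returned by the oracle affect the state only through comparisons and through vectors rounded to $O(\log(nR))$ bits. The number $\beta$ also has $O(\log(nR))$ bits, so Lemma~\ref{lem:PS} is only applied to numbers of this length. The entries of $z$ are at most $RT$ in absolute value. They have the common denominator $20\cdot2^B$ before the first weld, and each weld multiplies this denominator by an integer of $O(\log(nR))$ bits. Hence the heights always have $O(n\log(nR))$ bits.
\end{remark}

\section{A faster parallel algorithm for maximum flow}\label{sec:parallel}

We now compute a minimum-cost circulation in a network with real capacities and integer costs $c_0$ of absolute value at most $C$. By Remark~\ref{rem:circ}, maximum flow is a special case with $C=1$.

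\subsection{Making the optimum unique}

Choose $\rho(e)\in\{1,\dots,16m\}$ independently and uniformly for every arc, and set
\[
c(e)=n\big((16mn+1)\,c_0(e)+\rho(e)\big).
\]
A simple residual cycle that is negative for $c_0$ is also negative for $c$. So every circulation that is optimal for $c$ is optimal for $c_0$. The next lemma is the isolation lemma of~\cite{GSW12}. We include its proof to show that the capacities need not be integers.

\begin{lemma}[\cite{GSW12}]\label{lem:isolate}
With probability at least $7/8$, there is only one minimum-cost circulation for $c$.
\end{lemma}
\begin{proof}
Call an arc $e$ \emph{ambiguous} if two optimal circulations differ on $e$ and one of them has $x(e)\in\{0,u(e)\}$. If there are two optima, follow the line through them until it leaves the feasible region. This exhibits an ambiguous arc.

Fix $e$ and the costs of all other arcs. Let $x_1$ and $x_2$ be optimal when $e$ costs $\gamma_1$ and $\gamma_2$, respectively, where $\gamma_1<\gamma_2$. Adding the two optimality inequalities gives $x_1(e)\ge x_2(e)$. So at most one cost of $e$ admits both an optimum with $x(e)=0$ and one with $x(e)>0$. The same holds for the bound $u(e)$. Thus $e$ is ambiguous with probability at most $2/(16m)$.
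\end{proof}

\subsection{Implementing the oracle}

For an arc $e=(a,b)$ let $\delta_e(y)=y_a-y_b-c(e)$. Define
\[
F(y)=\sum_{e\in E}u(e)\,[\delta_e(y)]_+ .
\]
If $x:E\to\RR$ conserves flow at every vertex, then $\sum_ex(e)\delta_e(y)=-c^\top x$ for all $y$. Consequently,
\begin{equation}\label{eq:weak}
c^\top x\ge-F(y)\quad\text{for every circulation $x$ and every $y$.}
\end{equation}

\begin{lemma}\label{lem:strict}
Suppose $x^*$ is the unique optimal circulation for $c$, and let $R=n(1+\max_e|c(e)|)$. Then $F$ has an integral minimizer $y^*$ with $\|y^*\|_\infty\le R$ such that $\delta_e(y^*)=0$ only if $e$ is free in $x^*$.
\end{lemma}
\begin{proof}
Consider a simple residual cycle of $x^*$ that does not consist of a free arc and its own reverse. By uniqueness its cost is positive, and hence at least $n$. So no negative cycle arises if we subtract $1$ from the cost of every residual arc that comes from a non-free arc. Let $y^*_a$ be the least modified cost of a residual path, possibly empty, that starts at $a$.

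Then $\delta_e(y^*)\le-1$ if $x^*(e)=0$, $\delta_e(y^*)\ge1$ if $x^*(e)=u(e)$, and $\delta_e(y^*)=0$ if $e$ is free. It follows that $F(y^*)=\sum_ex^*(e)\delta_e(y^*)=-c^\top x^*$. By~\eqref{eq:weak}, $y^*$ minimizes $F$.
\end{proof}

Let $x^z$ be the pseudoflow that saturates every arc with $\delta_e(z)>0$ and is zero on all other arcs. The operation $\push(z)$ returns $g=\sum_ex^z(e)\nabla\delta_e$, the vector of net outflows of $x^z$.

Let $\delta_e'=-\delta_e$ if $\delta_e(z)>0$, and $\delta_e'=\delta_e$ otherwise. Then $\delta'_e(z)\le0$. The identity $[t]_+=t+[-t]_+$ gives, for all $y$,
\[
F(y)=F(z)+g^\top(y-z)+\sum_eu(e)\,[\delta'_e(y)]_+ .
\]
So (i)--(iii) hold if $\cmp(z,\hat z)$ returns the hinges $\delta'_e$ with $\delta'_e(\hat z)>0$, with weights $u(e)$. Both operations, as well as the sampling in line~\ref{line:sample}, take $\Ot(m)$ work and $\Ot(1)$ depth.

\subsection{Recovering the flow}

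Suppose Algorithm~\ref{alg} returns $(z,\We)$. Each weld is $\pm\delta_e$ for an arc $e$, which we call \emph{welded}. The welded arcs form a spanning tree of each group, and the net outflow of $x^z$ from each group is zero. So there is a unique way to change $x^z$ on the welded arcs so that flow is conserved at every vertex. Call the result $x$. It can be found in $O(n)$ sequential steps by peeling leaves. A priori, $x$ may be negative or exceed the capacity on a welded arc.

\begin{lemma}\label{lem:recover}
If $0\le x\le u$, then $x$ is an optimal circulation. If the optimal circulation $x^*$ is unique and all welds vanish at the vector $y^*$ of Lemma~\ref{lem:strict}, then $x=x^*$.
\end{lemma}
\begin{proof}
Welded arcs have $\delta_e(z)=0$, so $-c^\top x=\sum_ex(e)\delta_e(z)=F(z)$. By~\eqref{eq:weak}, no circulation costs less than $x$. This proves the first claim.

In the situation of the second claim, every welded arc is free in $x^*$, and $x$ is within its bounds on every other arc. Hence $x^*+\mu(x-x^*)$ is a circulation for small $\mu>0$. It costs at most as much as $x^*$, so uniqueness gives $x=x^*$.
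\end{proof}

The complete algorithm perturbs the costs, runs Algorithm~\ref{alg}, computes $x$, and repeats until it finds an $x$ with $0\le x\le u$. Its output is always correct. By Lemmas~\ref{lem:main}, \ref{lem:isolate}, \ref{lem:strict} and~\ref{lem:recover}, an attempt succeeds with probability at least $\frac78\cdot\frac34>\frac12$. We have $\log R=O(\log(nC))$, and Lemma~\ref{lem:solve} bounds the cost of $\solve$. By Remark~\ref{rem:bits}, all numbers have polynomial length. We have proved the following.

\begin{theorem}\label{thm:parallel}
A maximum flow in a directed network with $n$ vertices, $m$ arcs, and real arc and vertex capacities can be computed by a strongly polynomial Las Vegas algorithm with $\Ot(n)$ expected depth and $\Ot(mn)$ expected work. A minimum-cost circulation with real capacities and integer costs bounded by $C$ can be computed with $n\log^{O(1)}(nC)$ expected depth and $mn\log^{O(1)}(nC)$ expected work.
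\end{theorem}

\section{A faster algorithm for maximum flow in $k$-apex graphs}\label{sec:apex}

Let $A$ be a given set of $k$ vertices such that $G-A$ is planar. We may assume that $s,t\in A$. We will run Algorithm~\ref{alg} with heights on $A$ only, and implement the oracle by planar flows.

Add the return arc $(t,s)$, and subdivide every arc that joins two apices. Then detach each arc from its apex, replacing that endpoint by a new vertex of degree one, called a \emph{port}. The resulting network $G'$ is planar and has size $O(m)$. Let $\Pi$ be the set of ports, and let $a(i)$ be the apex from which port $i$ was detached.

Let $\XX$ be the set of pseudoflows in $G'$ that conserve flow at all vertices other than ports. For $x\in\XX$ let $\xi_i(x)$ be the net outflow of port $i$. We call $x$ \emph{balanced} if $\sum_{i:a(i)=a}\xi_i(x)=0$ for every $a\in A$. Balanced flows correspond exactly to circulations in $G$ with the return arc.

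\subsection{Greedy flows}

Let $\CC$ be an ordered partition of $\Pi$ into \emph{classes}. Let $\XX(\CC)$ be the set of flows in $\XX$ that have no residual path from a class to a later class. By the augmenting path criterion, these are the flows that simultaneously maximize the net outflow of every prefix of $\CC$. In particular, the net outflow of each class is the same for all of them. These are the lexicographically optimal flows of Megiddo~\cite{Megiddo74}, and one can be found by a standard recursion.

\begin{lemma}\label{lem:greedy}
For every $\CC$, a flow in $\XX(\CC)$ exists and can be computed in $O(m\log^4m)$ time.
\end{lemma}
\begin{proof}
If there is one class, return the zero flow. Otherwise compute a maximum flow from the first half of the classes to the second half. Let $U$ be the set of vertices reachable from the first half in the residual graph. Recurse on the residual networks induced by $U$ and by its complement, and add the three flows.

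No residual arc leaves $U$, and the recursive calls do not change this. So a residual path from a class to a later class would lie entirely inside $U$ or entirely outside $U$. The recursion excludes both. There are $O(\log m)$ levels of recursion. The networks on one level are planar and disjoint, so each level takes $O(m\log^3m)$ time by Lemma~\ref{lem:MSMS}.
\end{proof}

\subsection{Implementing the oracle}

Fix $\CC$ such that $\XX(\CC)$ contains a balanced flow. Give each port an integer cost $c_i$ with $|c_i|\le C$, and let the cost of $x$ be $\sum_ic_i\xi_i(x)$. For $y\in\RR^A$, the \emph{height} of port $i$ is $h_i(y)=y_{a(i)}-c_i$. Define
\[
F(y)=\max_{x\in\XX(\CC)}\ \sum_{i\in\Pi}\xi_i(x)\,h_i(y).
\]
Let $\CC^y$ be obtained by splitting each class of $\CC$ into sets of equal height, ordered by decreasing height.

Apply summation by parts within each class. On $\XX(\CC)$, this writes the sum defining $F(y)$ as a constant plus a positive combination of the net outflows of those prefixes of $\CC^y$ that are not prefixes of $\CC$. By Lemma~\ref{lem:greedy}, these outflows can be maximized simultaneously. So the flows that attain $F(y)$ are exactly those in $\XX(\CC^y)$.

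\begin{lemma}\label{lem:apexdual}
$F$ has an integral minimizer $y^*$ with $\|y^*\|_\infty\le2kC$. If $z$ is any minimizer of $F$, then the balanced flows in $\XX(\CC^z)$ are exactly the minimum-cost balanced flows in $\XX(\CC)$.
\end{lemma}
\begin{proof}
Let $x^*$ be a minimum-cost balanced flow in $\XX(\CC)$, and let $\gamma$ be its cost. Form a digraph on $A$ as follows. Whenever ports $i$ and $j$ lie in one class and $x^*$ has a residual path from $i$ to $j$, add an arc from $a(i)$ to $a(j)$ of length $c_i-c_j$. This digraph has no negative cycle. Otherwise, sending a small amount along all the corresponding paths would lower the cost, while preserving both balance and the net outflow of every class.

Let $y^*_a$ be the least length of a path, possibly empty, that starts at $a$. Then $h_i(y^*)\le h_j(y^*)$ for all pairs $i,j$ as above, so $x^*\in\XX(\CC^{y^*})$.

For a balanced flow $x$ and any $y$, the sum $\sum_i\xi_i(x)h_i(y)$ is minus the cost of $x$. Hence $F(y)\ge-\gamma=F(y^*)$ for all $y$. Finally, a balanced flow of $\XX(\CC)$ lies in $\XX(\CC^z)$ if and only if it attains $F(z)=-\gamma$, that is, if and only if its cost is $\gamma$.
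\end{proof}

\begin{lemma}\label{lem:apexoracle}
For this function $F$, both $\push$ and $\cmp$ can be implemented in $O(m\log^4m)$ time.
\end{lemma}
\begin{proof}
$\push(z)$ computes $x\in\XX(\CC^z)$ and returns the vector $g$ with $g_a=\sum_{i:a(i)=a}\xi_i(x)$. For all $y$ we have $\sum_i\xi_i(x)h_i(y)=F(z)+g^\top(y-z)$, so $g$ is a subgradient.

$\cmp(z,\hat z)$ computes $\hat x\in\XX(\CC^{\hat z})$ and regards $\hat x-x$ as a flow in the residual graph of $x$. It cancels the cycles of this flow by Lemma~\ref{lem:ST}, and decomposes the rest into paths between ports. We only need the endpoints and the amount of each path. To find them, scan the vertices in topological order. At each vertex keep a list of pairs (port of origin, amount) in a balanced search tree. The list is concatenated from the incoming arcs and split among the outgoing arcs. Each arc splits at most one pair, so we obtain $O(m)$ paths in $O(m\log m)$ time.

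Consider a path $Q$ from $i$ to $j$ with amount $r_Q$, and let $\delta_Q=h_i-h_j$. The path is residual for $x$, and its reverse is residual for $\hat x$. Since both flows lie in $\XX(\CC)$, the ports $i$ and $j$ are in the same class of $\CC$. Since $x\in\XX(\CC^z)$ and $\hat x\in\XX(\CC^{\hat z})$, we also have $\delta_Q(z)\le0\le\delta_Q(\hat z)$. We return the hinges $\delta_Q$ with $\delta_Q(\hat z)>0$, with weights $r_Q$. This gives (i).

Adding any subset of the paths to $x$ respects the capacities and preserves the net outflow of every class, so it yields a flow in $\XX(\CC)$. Given $y$, add the returned paths that have $\delta_Q(y)>0$. This proves (ii). Adding all the paths produces the port outflows of $\hat x$, and the paths that were not returned have $\delta_Q(\hat z)=0$. This proves (iii).
\end{proof}

\subsection{Recovering the flow}

A \emph{phase} chooses port costs, finds a minimizer $z$ of $F$, and replaces $\CC$ by $\CC^z$. To find $z$, we run Algorithm~\ref{alg} on the ground set $A$ with $R=2kC$. We do so $O(\log k)$ times and keep the output with the least value of $F$. By Lemma~\ref{lem:main}, this fails to give a minimizer with probability at most $1/(30k)$.

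We start with a single class, so that $\XX(\CC)=\XX$ contains the zero flow. In the first phase, the port at $t$ of the return arc has cost $-1$, and all other ports have cost $0$. By Lemma~\ref{lem:apexdual}, as long as no phase fails, $\XX(\CC)$ contains a balanced flow, and after the first phase every such flow is a maximum flow.

The later phases determine the flow on the ports. We cannot put random costs on arcs inside the planar network, because Lemma~\ref{lem:MSMS} does not handle costs. Instead we use the girth-doubling argument of~\cite{FGT16}. The \emph{tie graph} of $\CC$ is the bipartite multigraph whose nodes are the apices and the classes. For each port $i$ it has an edge that joins $a(i)$ to the class of $i$. Let $\nu=k+|\Pi|$. Each later phase draws the port costs independently and uniformly from $\{1,\dots,C\}$, where $C=20k\nu^4$.

\begin{lemma}\label{lem:forest}
After $1+\lceil\log_2k\rceil$ phases with random costs, the tie graph is a forest with probability at least $9/10$.
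\end{lemma}
\begin{proof}
A phase only splits class nodes. So a cycle of the new tie graph is a closed trail of the old one, that is, a closed walk with distinct edges. Two ports that meet at a class node of the cycle have equal height, and two ports that meet at an apex share the term $z_a$. Hence the alternating sum of the costs along the cycle is zero. For a fixed closed trail, this has probability at most $1/C$.

There are at most $\nu^2$ closed trails of length $2$. So, except with probability $1/(20k)$, no cycle of length $2$ remains after the first random phase. Now suppose the tie graph has no cycle of length at most $2\ell$. Then a trail of length at most $\ell$ is a path, and it is determined by its endpoints. A closed trail of length at most $4\ell$ consists of four such trails, so there are at most $\nu^4$ of them. Except with probability $1/(20k)$, the next phase leaves no cycle of length at most $4\ell$.

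No cycle of the tie graph is longer than $2k$. The lemma follows by a union bound over at most $2k$ phases.
\end{proof}

Suppose the tie graph is a forest, and let $x$ be a balanced flow in $\XX(\CC)$. We know the sum of the values $\xi_i(x)$ at every node of the forest. It is zero at an apex, and at a class it can be read from any flow given by Lemma~\ref{lem:greedy}. Peeling leaves therefore determines every $\xi_i(x)$.

Set the capacity of the arc at port $i$ to $|\xi_i(x)|$. Compute a maximum flow in $G'$ from the ports with $\xi_i(x)>0$ to those with $\xi_i(x)<0$. Since $x$ saturates all the port arcs, so does the computed flow. It is thus balanced and agrees with $x$ on the return arc, so it gives a maximum flow in $G$.

There are at most $3k$ phases, so the whole procedure succeeds with probability at least $4/5$. We check in $O(m)$ time that the result is a feasible flow with no augmenting path, and start again if it is not. An attempt has $O(\log k)$ phases, and each phase has $O(k\log k\log m)$ pulses. By Lemmas~\ref{lem:solve} and~\ref{lem:apexoracle}, a pulse takes $\Ot(m)$ expected time. Every greedy flow is computed afresh from the input capacities, so by Remark~\ref{rem:bits} all numbers have polynomial length.

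\begin{theorem}\label{thm:apex}
A maximum flow in a directed network with $m$ arcs, real arc capacities, and a given set of $k$ apices can be computed by a strongly polynomial Las Vegas algorithm in $\Ot(km)$ expected time.
\end{theorem}

\end{document}
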